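\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}

\title{Nonvanishing cohomology for simple modules of finite Chevalley groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\ext}{\operatorname{Ext}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}
\maketitle

\begin{abstract}
We show that every nonprojective simple module for a finite simple Chevalley group, in the defining characteristic, has nonzero cohomology in infinitely many degrees. This settles, for these groups and for groups with such components, the conjecture that every simple module in the principal block has nonzero cohomology.
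\end{abstract}

\section{Introduction}
Let $G$ be a finite group and $k=\bar\F_p$. A simple $kG$-module $S$ with $H^*(G;S)\neq0$ must belong to the principal block. The converse is a conjecture going back to the work of Linnell and Stammbach in the 1980s; see \cite[p.~42]{BCR} and \cite[Conj.~1.1]{LXZ}. We prove it for the Chevalley groups, that is, the untwisted groups of Lie type, in their defining characteristic. There is no restriction on the prime, the field or the rank.

\begin{thm}\label{main}
Let $\Gamma$ be a finite simple Chevalley group of characteristic $p$, and $S$ a nonprojective simple $k\Gamma$-module. Then
\[ H^n(\Gamma;S)\neq0 \]
for infinitely many $n$.
\end{thm}

We in fact determine all pairs of simple modules with $\ext^{>0}_{k\Gamma}(S,T)\neq0$ (Corollary~\ref{ext}). We also prove the conjecture for every $G$ such that the components of $G/O_{p'}(G)$ are, modulo their centers, Chevalley groups of characteristic $p$ (Theorem~\ref{components}). This includes $GL_n(\F_{p^r})$. The conjecture for arbitrary finite groups remains open; in particular we do not treat the twisted groups.

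The conjecture was proved for soluble groups by Linnell~\cite{Linnell} and for $p$-constrained groups by Linnell and Stammbach~\cite{LS}. The latter result is the case of Theorem~\ref{components} in which there are no components. A weak form for general groups appears in~\cite{LXZ}. By work of Benson, Carlson and Robinson~\cite{BCR} and Benson~\cite{Benson95}, a module in the principal block has nonzero cohomology unless its variety lies in the \emph{nucleus}, the locus coming from subgroups whose centralizers are not $p$-nilpotent. This disposes of the groups in which all elements of order $p$ have $p$-nilpotent centralizer. Every other group, for example $PSL_n(\F_{p^r})$ with $n\geq4$, has nonprojective modules in its principal block with no cohomology at all. The problem is to show that these are never simple.

Our strategy comes from Sprehn~\cite{Sprehn}, who treated trivial coefficients when the Coxeter number is at most $p$. He detects a transferred class on an elementary abelian group of regular unipotent elements, where only one term of the double coset formula survives. Such a group need not exist for small $p$, and a simple module may be free over it. We use instead a root element of the algebraic group which is far from rational but commutes with all of its Frobenius conjugates. It gives a point in the variety of an elementary abelian subgroup at which, once again, a single double coset survives.

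Most of the work is to show that this point lies in the variety of $S$. For that we rewrite shifted cyclic subgroups in terms of divided powers, in the spirit of the comparisons between finite and infinitesimal groups in~\cite{LN,Friedlander,Sobaje}. For small $p$ the higher divided powers cannot be ignored, and we remove them one at a time by descending through Levi subgroups.

\section{Notation for Chevalley groups and their modules}
Put $q=p^r$. Let $\bar G$ be a simple, simply connected algebraic group over $k$, split over $\F_p$. Write $\sigma$ for its $p$-Frobenius map, $F=\sigma^r$, and $\Gamma=\bar G^F/Z(\bar G^F)$. This group is simple except in the cases $A_1(2)$, $A_1(3)$, $C_2(2)$, $G_2(2)$. We count the derived groups of the last two among the {\bf simple Chevalley groups}, and deal with them in the appendix. Elsewhere $\Gamma$ is assumed simple.

Let $\Phi$ be the root system, $W$ the Weyl group, $\Delta$ the simple roots and $\theta$ the highest root. We follow the numbering and coordinates of Bourbaki~\cite{Bourbaki}, regard $B_2$ as $C_2$, and call all roots of a simply-laced system long. On a rational module, the root subgroup $X_\beta$ acts by $x_\beta(t)=\sum_n t^ne_\beta^{(n)}$. For a connected $K\subseteq\Delta$ with highest root $\theta_K$, let $d(K)$ be the height of the coroot $\theta_K^\vee$:
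\[
\begin{array}{c|ccccccccc}
K&A_n&B_n&C_n&D_n&E_6&E_7&E_8&F_4&G_2\\\hline
d(K)&n&2n-2&n&2n-3&11&17&29&8&3
\end{array}
\]

By Steinberg~\cite{Steinberg}, every simple $k\Gamma$-module has the form
\[ S=L(\lambda_0)\otimes L(\lambda_1)^{[1]}\otimes\cdots\otimes L(\lambda_{r-1})^{[r-1]}, \]
where the $\lambda_j$ are $p$-restricted and $[j]$ denotes the twist by $\sigma^j$. Call $p$ {\bf special} if $p=2$ in type $B$, $C$ or $F$, or $p=3$ in type $G$. In that case each $L(\lambda_j)$ factors further, into modules whose highest weights are supported on the long and on the short simple roots respectively.

A {\bf position} is an index $j\in\{0,\dots,r-1\}$, together with a root length if $p$ is special. We say that $S$ is {\bf deficient} there if $\langle\lambda_j,\alpha^\vee\rangle<p-1$ for some simple root $\alpha$ (of the given length). The only simple module which is nowhere deficient is the Steinberg module, which is projective.

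For the facts about varieties in this paragraph, see~\cite[ch.~5]{Benson}. An operator $\xi$ with $\xi^p=0$ {\bf acts freely} if all its Jordan blocks have size $p$; this is an open condition. For an elementary abelian $p$-group $E$, put $V_E=k\otimes_{\F_p}E$. To $x=\sum c_a\otimes a$ attach $\xi_x=\sum c_a(a-1)\in kE$, which is well defined modulo the square of the radical. The rank variety $V_E(N)$ of a module $N\neq0$ is the set of $x$ for which $\xi_x$ does not act freely. We have
\[ V_E(N^*)=V_E(N),\qquad V_E(N\otimes N')=V_E(N)\cap V_E(N'). \]
We identify $V_E$ with the maximal ideal spectrum of $H^{\mathrm{ev}}(E;k)$, naturally in $E$, so that rank varieties become support varieties. Say that $x$ {\bf spans} $E$ if it lies in no $V_{E'}$ with $E'<E$.

\begin{defn}
A {\bf witness} for $S$ is an elementary abelian $p$-subgroup $1\neq E\leq\Gamma$ whose centralizer in $\aut(\Gamma)$ is a $p$-group, together with a point $x\in V_E(S)$ which spans $E$.
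\end{defn}

\section{Commuting root elements}
This section and the next prove the following.

\begin{prop}\label{witness}
Two simple $k\Gamma$-modules which are deficient in the same position have a common witness.
\end{prop}

Grade the roots by the coefficient of the simple root $\alpha_t$ in the table below. Let $P$ be the corresponding maximal parabolic subgroup of $\bar G$, with Levi factor $M$. Let $A$ be the product of the root subgroups in the listed degrees.
\[
\begin{array}{l|c|c}
\text{type}&t&\text{degrees}\\\hline
A_n,\ B_n,\ D_n,\ E_6&1&1\\
C_n&n&1\\
E_7&7&1\\
E_8,\ q\not\equiv1\bmod3&2&3\\
E_8,\ q\equiv1\bmod3&2&2,3\\
F_4,\ p=2&4&2\\
F_4,\ p\neq2&2&2,3\\
G_2,\ p=3&1&3\\
G_2,\ p\neq3&1&2,3
\end{array}
\]
Each list ends with the degree of $\theta$, and each listed degree is more than half of it. The commutator formula therefore shows that $A$ is a vector group in the root coordinates, on which $P$ acts linearly by conjugation. We take $E=A^F$, regarded as a subgroup of $\Gamma$. For $SL_{n+1}$ it consists of the upper unitriangular matrices which differ from the identity only in the first row.

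\begin{lemma}\label{centralizer}
The centralizer of $E$ in $\aut(\Gamma)$ is a $p$-group.
\end{lemma}

\begin{proof}
An automorphism $\phi$ centralizing $E$ preserves $N_\Gamma(E)$, which is the maximal parabolic subgroup belonging to $\alpha_t$. Write $\phi$ as a product of inner, diagonal, graph and field automorphisms~\cite[Thm.~12.5.1]{Carter}. The graph part must fix the node $t$, so it is trivial except possibly in type $D_n$. The inner-diagonal part lies in the corresponding parabolic subgroup of the adjoint group. These parts act $\F_q$-linearly on $E$, so the field part is trivial. Thus $\phi$ extends to a linear map of $A$, which is the identity.

In the adjoint group, the kernel of the action of the Levi factor on the graded pieces of $A$ contains none of its simple factors, and so is central. The center is $k^\times$, acting in degree $j$ by $j$th powers. In each line of the table, no element of $\F_q^\times-\{1\}$ acts trivially. In type $D_n$ a nontrivial graph part would induce an outer automorphism of the Levi factor, which is impossible as the latter acts faithfully on $A$. Hence $\phi$ lies in the unipotent radical.
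\end{proof}

A {\bf row} is a tuple of long roots any two of which make an angle $\pi/3$. A {\bf hook} of length $m$ is a tuple of roots isometric to the standard one,
\[ (\eps_1+\eps_2,\ \dots,\ \eps_1+\eps_m,\ \eps_1-\eps_2). \]

\begin{lemma}\label{element}
There is $b\in A$, lying in no $\F_q$-rational hyperplane, with the following property. Put $b_i=F^{-i}(b)$. Then one element of $P$ conjugates $b_i$ into $X_{\beta_i}$ for all $0\leq i<m$, where $(\beta_0,\dots,\beta_{m-1})$ is:
\begin{enumerate}[(a)]
\item a row of length $n$, $5$, $3$, $1$ in the respective types $A_n$, $E_8$ ($q\not\equiv1\bmod3$), $F_4$ ($p=2$), $G_2$ ($p=3$);
\item the row $(\eps_1+\eps_2,\dots,\eps_1+\eps_n)$ in type $B_n$;
\item the standard hook of length $n-1$ in type $D_n$, and a hook of length $4$, $5$ in types $E_6$, $E_7$;
\item a tuple of $n$, $3$, $2$ pairwise orthogonal long roots in the respective types $C_n$, $E_8$ ($q\equiv1\bmod3$), $F_4$ ($p\neq2$);
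\item a single short root in type $G_2$ ($p\neq3$).
\end{enumerate}
In cases (a)--(d) we have $q^m\geq d(\Delta)$.
\end{lemma}

Applying powers of $F$, we see that every $b_i$ is $P$-conjugate into $X_{\beta_0}$.

\begin{proof}
The inequality is immediate from the table of $d(K)$. We use repeatedly that a generic vector in $k^n$ and its first $n-1$ Frobenius conjugates form a basis (Moore's determinant), and the analogue for pairs of vectors.

In types $A_n$, $E_8$ and $G_2$ of (a), $A$ is the natural module of a special linear group, and a generic $b$ will do. In type $C_n$, $A$ is the space of symmetric matrices, and we take $b=aa^{\mathsf T}$ with $a$ generic.

Next suppose the degrees are $2,3$. Choose a root $\beta$ of degree $2$, long unless the type is $G_2$, and let $b$ be generic in the $P$-orbit of $x_\beta(1)$. This orbit is irreducible and spans $A$, so $b$ avoids the finitely many rational hyperplanes. That proves (e). The degree $2$ part of $b$ is a generic $a\wedge a'\in\Lambda^2k^8$ in type $E_8$, and a generic $a^2\in S^2k^3$ in type $F_4$. After conjugating by $M$, the degree $2$ parts of $b_0,\dots,b_{m-1}$ thus lie in root subgroups for orthogonal long roots $\beta_i$. The degree $3$ part of $b_i$ can be removed by conjugating with elements of those $X_\gamma$ for which $\gamma$ has degree $1$ and $\gamma+\beta_i$ is a root. These do not move the other $b_j$, since otherwise $\gamma+\beta_i+\beta_j$ would be a root of degree $5$. This proves (d).

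There remain $B_n$, $D_n$, $E_6$, $E_7$, and $F_4$ with $p=2$. Let $c$ be a bipartite Coxeter element of the Weyl group of $M$, and $h$ its order. Let $B_M$ be the standard Borel subgroup of $M$. Consider the variety of those $y\in M/B_M$ for which $(y,F^{-1}y)$ has relative position $c$. It is stable under $M^F$, and is irreducible by Lusztig~\cite{Lusztig}. To $y=gB_M$ attach the line $gX_\theta g^{-1}\subset A$. No proper $M^F$-submodule of $A$ contains such a line: either $A$ is simple, or it is an orthogonal module in characteristic $2$ whose only nonzero proper submodule is its nonsingular radical. By irreducibility, the line of a generic $y$ lies in no rational hyperplane. Let $b$ span it.

In each case $m-1\leq h/2$, so $\ell(c^{m-1})=(m-1)\ell(c)$. Hence the sequence $(F^{-i}y)_{i<m}$ is $M$-conjugate to $(c^iB_M)_{i<m}$, and we may take $\beta_i=c^i\theta$. In types $B_n$, $D_n$ and $F_4$, the element $c$ moves the second coordinate of $\theta=\eps_1+\eps_2$ through a negative cycle of length $n-1$, $n-2$ and $3$ respectively. After a further conjugation in $M$, this gives the stated tuples.

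In types $E_6$ and $E_7$, only one simple reflection of $M$ moves $\theta$. It follows that the numbers $(\theta,c^i\theta)$ are unchanged by cyclically permuting the factors of $c$, so we may compute them with any Coxeter element. Taking $s_2s_4s_3s_5s_6$ in $E_6$ gives $1,1,0$ for $i=1,2,3$. Taking $s_1s_3s_4s_2s_5s_6$ in $E_7$ gives $1,1,1,0$ for $i=1,\dots,4$. These are the inner products of a hook.
\end{proof}

The maps $c\otimes a\mapsto c\cdot\sigma^j(a)$, for $0\leq j<r$, identify $V_E$ with $A^r$. Our witness will be the point
\[ x=(b,0,\dots,0). \]
Every $\F_p$-linear form on $E$ is the trace of an $\F_q$-linear form $f$, and its value at $x$ is $f(b)$. Therefore $x$ spans $E$.

\section{Nonfree actions}
We now show that $x$ lies in the required rank varieties. Two facts of linear algebra are needed. The first is~\cite[Prop.~2.2]{FP}, and the second is proved in the appendix.

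\begin{lemma}\label{operators}
Let $u,f,g$ be commuting operators on a finite-dimensional $k$-vector space, with $u^p=f^p=g^p=0$.
\begin{enumerate}[(a)]
\item $u$ acts freely if and only if $u+fg$ does.
\item If $f^{p-1}=0$, then $u$ acts freely if and only if $u+f$ does.
\end{enumerate}
\end{lemma}

For $a\in A$, write $\sum_n t^na^{(n)}$ for the action of the one-parameter subgroup $t\mapsto ta$ on a rational module. The operators $a^{(n)}$ with $n>0$ commute and have $p$th power zero.

\begin{lemma}\label{divided}
Given $j$, define $0\leq n_0<r$ by $n_0\equiv-j\bmod r$, and put $n_i=n_0+ri$. Then $\xi_x$ acts freely on $L(\lambda)^{[j]}$ if and only if
\begin{equation}\label{xi}
\sum_{i\geq0}(\sigma^{-n_0}b_i)^{(p^{n_i})}
\end{equation}
acts freely on $L(\lambda)$.
\end{lemma}

\begin{proof}
Write $a_\gamma$ for the root coordinates of $a\in A$. Modulo products of two or more of the operators $e_\gamma^{(p^n)}$, we have
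\[ \sigma^j(a)-1\equiv\sum_{n\geq0}\sum_\gamma a_\gamma^{p^{n+j}}e_\gamma^{(p^n)},
\qquad a^{(p^n)}\equiv\sum_\gamma a_\gamma^{p^n}e_\gamma^{(p^n)}. \]
So both operators in the statement are congruent to $\sum_i\sum_\gamma b_\gamma e_\gamma^{(p^{n_i})}$. Apply Lemma~\ref{operators}(a).
\end{proof}

Fix a restricted weight $\lambda$, an integer $n_0\geq0$ and a simple root $\alpha$ such that
\begin{equation}\label{standing}
n_0\geq1\quad\text{or}\quad\langle\lambda,\alpha^\vee\rangle<p-1,
\end{equation}
and keep $n_i=n_0+ri$. For $J\subseteq\Delta$, let $L_J$ be the sum of the weight spaces of $L(\lambda)$ with weights in $\lambda+\bbZ J$. It is a nonzero direct summand of $L(\lambda)$ for the Levi subgroup of $J$.

Consider a tuple $(\beta_0,\dots,\beta_{m-1})$ of roots in $\bbZ J$ whose root subgroups commute. Call it {\bf $J$-good} if, for all scalars $c_i\in k$, the operator
\[ \sum_{i<m}c_i\,e_{\beta_i}^{(p^{n_i})} \]
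does not act freely on $L_J$. The empty tuple is $J$-good. The property is invariant under the Weyl group $W_J$, passes to initial segments, and persists when $J$ is enlarged. We have two further ways of verifying it.

\begin{lemma}\label{rules}
\leavevmode
\begin{enumerate}[(a)]
\item (Deletion.) Let $\beta$ be a long root of a connected component $K$ of $J$. Suppose that $q^i>d(K)$, or that $q^i=d(K)$ and $\alpha\in K$. Then $(e_\beta^{(p^{n_i})})^{p-1}$ vanishes on $L_J$. In particular, a tuple with last entry $\beta_i=\beta$ is $J$-good if $(\beta_0,\dots,\beta_{i-1})$ is.
\item (Shortening.) Suppose $p$ is odd and $\beta_i=\gamma+\delta$, where $\gamma,\delta$ are orthogonal short roots and $X_\gamma,X_\delta$ commute with $X_{\beta_j}$ for all $j\neq i$. If the tuple becomes $J$-good on replacing $\beta_i$ by $\gamma$, then it is $J$-good.
\end{enumerate}
\end{lemma}

\begin{proof}
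(a) Every weight $\mu$ of $L_J$ satisfies
\[ |\langle\mu,\beta^\vee\rangle|\leq\langle\lambda,\theta_K^\vee\rangle\leq(p-1)d(K)\leq(p-1)q^i\leq(p-1)p^{n_i}. \]
By the hypothesis and~\eqref{standing}, one of the last three inequalities is strict. The operator in question raises $\langle\mu,\beta^\vee\rangle$ by $2(p-1)p^{n_i}$, so it is zero. Now use Lemma~\ref{operators}(b).

(b) For $v\neq0$ and any $w$, an element of $X_\delta$ conjugates $t\mapsto x_\gamma(vt)$ to $t\mapsto x_\gamma(vt)x_{\beta_i}(wt)$. It fixes the other terms of the operator. Failure to act freely is a closed condition, so it persists at $v=0$.
\end{proof}

\begin{lemma}\label{good}
If $p$ is special, assume that $\alpha$ is long. In type $D_4$, assume that $\alpha\neq\alpha_1$. Then the tuples in Lemma~\ref{element}(a)--(d) are $\Delta$-good.
\end{lemma}

\begin{proof}
We first claim that \emph{if $J$ has type $A$ and contains $\alpha$, then every row in $\bbZ J$ is $J$-good.} A row of length $m$ spans a subsystem of type $A_m$, which $W_J$ can move to a subdiagram containing $\alpha$. There we may delete the last entry, since $q^{m-1}\geq m$. The claim follows by induction.

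This settles type $A_n$, type $G_2$ with $p=3$, and type $B_n$ with $\alpha$ long. It also settles the row in $E_8$, where all subsystems of type $A_5$ are conjugate and every node lies in a subdiagram of that type. We go through the other cases.

\emph{Type $B_n$, $\alpha=\eps_n$.} Conjugate the row to
\[ (\eps_n+\eps_1,\ \eps_n-\eps_{n-1},\ \dots,\ \eps_n-\eps_2), \]
and shorten its first entry to $\alpha$. For $i\geq1$, the entries $0,\dots,i$ now lie in the subdiagram $B_{i+1}$, and $q^i\geq2i$. So we may delete the entries from right to left, finishing with $J=\{\alpha\}$.

\emph{Type $C_n$.} We may take the tuple to be $(2\eps_n,\dots,2\eps_1)$. The entries $0,\dots,i$ lie in $C_{i+1}$, and $q^i\geq i+1$. So we may delete entry $i$ whenever $\alpha\in C_{i+1}$. If $\alpha$ is long, we are done. If $\alpha=\eps_s-\eps_{s+1}$, then $n-s$ entries remain. Conjugate them to $(2\eps_s,2\eps_n,\dots,2\eps_{s+2})$ and shorten the first to $\alpha$. The entries $0,\dots,i$ now lie in the disconnected diagram $\{\alpha\}\cup C_i$. As $q^i>i$, they can all be deleted.

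\emph{Type $D_4$.} The hook is conjugate into the subdiagram $\{\alpha_2,\alpha_3,\alpha_4\}$ of type $A_3$. As $q^2\geq3$, we may delete its last entry and apply the claim.

\emph{Types $D_n$ ($n\geq5$), $E_6$, $E_7$.} Choose a subdiagram $J\ni\alpha$ of type $D_l$, with respectively $l=n$, $l=5$, and $l\in\{5,6\}$. Our hook is conjugate to the standard hook of length $m$ in $J$. In types $E_6$ and $E_7$ this holds because the subsystems of type $D_4$, respectively $D_5$, form one conjugacy class, and $W$ induces all their automorphisms. Since $q^{m-1}\geq2l-3$, we may delete the last entry. What remains is a row. It is $W_J$-conjugate into either of the subdiagrams of type $A_{l-1}$, because $m<l$ or $m=l=5$. One of these contains $\alpha$, and the claim applies.

\emph{Type $E_8$, orthogonal triple.} Such triples form one $W$-orbit, and every node is one of three pairwise nonadjacent nodes. So we may take the triple to consist of simple roots, with $\beta_0=\alpha$. All entries can then be deleted, with $J$ of type $3A_1$.

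\emph{Type $F_4$, $p=2$.} The row spans a subsystem of long roots of type $A_3$, so it is conjugate into the subdiagram $B_3$. Delete its last entry, using $q^2\geq4$. The remaining pair is conjugate within $B_3$ into the subdiagram $\{\alpha_1,\alpha_2\}$, where the claim applies.

\emph{Type $F_4$, $p$ odd.} Pairs of orthogonal long roots form one $W$-orbit. If $\alpha\neq\alpha_1$, conjugate the pair into the subdiagram $C_3$ and use the argument for type $C$. If $\alpha=\alpha_1$, the roots orthogonal to $\alpha$ form a system of type $C_3$ containing $\alpha_3$. Choose in it a short root $\delta$ with $\alpha_3+\delta$ long. We may take the pair to be $(\alpha_1,\alpha_3+\delta)$. Shorten it to $(\alpha_1,\alpha_3)$, and delete both entries with $J=\{\alpha_1,\alpha_3\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{witness}]
Isomorphisms of groups carry witnesses to witnesses. If $p$ is special, the special isogeny identifies $\Gamma$ with the group of dual type, and permutes the positions so as to exchange long and short~\cite[\S11]{Steinberg}. Using this and a field automorphism, we may assume that the given position has $j=0$, and is long if $p$ is special. For each of the two modules choose a simple root $\alpha$ exhibiting the deficiency. In type $D_4$, use triality to arrange that neither is $\alpha_1$.

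Let $S$ be either module. By Lemma~\ref{centralizer} and the tensor product formula, it suffices to show that $\xi_x$ acts freely on none of the factors $L(\lambda_j)^{[j]}$. Put $\lambda=\lambda_j$, and take $n_0$ as in Lemma~\ref{divided}. Then~\eqref{standing} holds, and we must show that the operator~\eqref{xi} does not act freely.

Case (e) of Lemma~\ref{element} is Lemma~\ref{G2} in the appendix. In the other cases every $\sigma^{-n_0}b_i$ is $P$-conjugate into a long root subgroup, and $q^m\geq d(\Delta)$. So Lemmas~\ref{rules}(a) and~\ref{operators}(b) let us discard the terms with $i\geq m$. The sum of the others is conjugate to an operator $\sum_{i<m}c_ie_{\beta_i}^{(p^{n_i})}$, which does not act freely by Lemma~\ref{good}.
\end{proof}

\section{Transfer}
We now turn a witness into cohomology classes. This could also be done with Benson's theorem on the nucleus~\cite{Benson95}. Sprehn's double coset argument, localized at a point, gives a short direct proof, in a form that we need again in the next section.

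For a finite group $G$, let $V_G$ be the maximal ideal spectrum of $H^{\mathrm{ev}}(G;k)$. By Quillen's stratification~\cite[\S5.6]{Benson}, each point of $V_G$ comes from a pair $(E,x)$ with $x$ spanning $E$, and this pair is unique up to conjugacy in $G$.

\begin{thm}\label{transfer}
Let $N$ be a finite-dimensional $kG$-module, $1\neq E\leq G$ an elementary abelian $p$-subgroup, and $C=C_G(E)$. Suppose that $x$ spans $E$, and that its image in $V_C$ lies in the support of $H^*(C;N)$. Then
\[ \tr:H^n(C;N)\to H^n(G;N) \]
is nonzero for infinitely many $n$. The support condition holds if $C$ is a $p$-group and $x\in V_E(N)$.
\end{thm}

\begin{proof}
Let $\mm\subset H^{\mathrm{ev}}(G;k)$ be the (inhomogeneous) maximal ideal given by $x$. For $K\leq G$ put
\[ Q(K)=H^*(K;N)/\mm H^*(K;N). \]
By finite generation this is finite-dimensional. It is the direct sum of its localizations $Q(K)_y$ at the points $y\in V_K$ above $\mm$, and $Q(C)_x\neq0$ by Nakayama's lemma. Restriction, conjugation and transfer induce maps among these spaces. For $K\leq K'$, restriction and transfer are linear over $H^{\mathrm{ev}}(K';k)$. So they connect $Q(K)_y$ only with the summand of $Q(K')$ at the image of $y$.

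Consider the composite
\[ Q(C)_x\xrightarrow{\tr}Q(G)\xrightarrow{\res}Q(C)\to Q(C)_x. \]
The term of a double coset $CgC$ factors through $Q(C\cap gCg^{-1})$. It vanishes unless some point for this intersection maps both to $(E,x)$ in $V_C$ and to $(gEg^{-1},gx)$ in $V_{gCg^{-1}}$. Since $E$ is central in $C$, Quillen's theorem forces these two pairs to be equal. Then $g$ normalizes $E$ and fixes $x$. As $x$ spans $E$, we get $g\in C$. Only the identity coset contributes, and the composite is the identity.

The image $I$ of the transfer therefore satisfies $I\neq\mm I$. If $I$ were finite-dimensional, all classes of positive degree would act nilpotently on it. Since $x\neq0$, one of them lies outside $\mm$, and we would have $I=\mm I$.

Finally, for a $p$-group $C$ the support of $H^*(C;N)$ is the support variety of $N$, as $k$ is the only simple module~\cite[\S5.7]{Benson}. This contains the image of $V_E(N)$.
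\end{proof}

\begin{cor}\label{ext}
Let $S,T$ be simple $k\Gamma$-modules. If they are deficient in a common position, then $\ext^n_{k\Gamma}(S,T)\neq0$ for infinitely many $n$. Otherwise $\ext^n_{k\Gamma}(S,T)=0$ for all $n>0$.
\end{cor}

\begin{proof}
In the first case, apply Theorem~\ref{transfer} to $S^*\otimes T$ and a common witness. In the second, at each position one of $S^*$ and $T$ has the same tensor factor as the Steinberg module. So the Steinberg module is a tensor factor of $S^*\otimes T$, which is therefore projective.
\end{proof}

The trivial module is deficient in every position, so Theorem~\ref{main} follows. For $C_2(2)'$ and $G_2(2)'$ use Lemma~\ref{small} in place of Proposition~\ref{witness}.

\section{Groups with Chevalley components}
Recall that a component of a finite group is a subnormal quasisimple subgroup. Our definition of a witness involves all of $\aut(\Gamma)$ in order to allow the following extension.

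\begin{thm}\label{components}
Let $G$ be a finite group such that every component of $G/O_{p'}(G)$ is, modulo its center, a simple Chevalley group of characteristic $p$. Let $S$ be a simple module in the principal block of $kG$. Then $H^*(G;S)\neq0$. If $p$ divides $|G|$, this holds in infinitely many degrees.
\end{thm}

\begin{proof}
We argue by induction on $|G|$. The subgroup $O_{p'}(G)$ acts trivially on $S$, and dividing by it changes neither the principal block nor the cohomology. So assume $O_{p'}(G)=1\neq G$. We use that the restriction of $S$ to a normal subgroup is a sum of simple modules in its principal block.

Suppose first that $O_p(G)\neq1$. Let $E$ be the group of elements of order dividing $p$ in $Z(O_p(G))$, and let $C=C_G(E)$. Both are normal in $G$, and $E$ acts trivially on $S$. Since $E$ is a central $p$-subgroup of $C$, the summands of $S|_C$ lie in the principal block of $C/E$. Also $O_{p'}(C/E)=1$, and the components of $C/E$ are central quotients of components of $G$. By induction, $H^*(C/E;S)\neq0$.

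Take a nonzero class of least degree. The spectral sequence of the central extension has
\[ E_2=H^*(C/E;S)\otimes H^*(E;k), \]
so no differential hits this class, and its inflation $u\in H^*(C;S)$ is nonzero. Under the multiplication map $E\times C\to C$, the class $u$ pulls back to $1\otimes u$. If $\zeta u=0$ for a homogeneous $\zeta\in H^{\mathrm{ev}}(C;k)$, pulling back therefore gives $\res_E(\zeta)\otimes u=0$, whence $\res_E(\zeta)=0$. So the support of $H^*(C;S)$ contains the image of $V_E$. Apply Theorem~\ref{transfer} to any point spanning $E$.

Now suppose that $O_p(G)=1$. The generalized Fitting subgroup of $G$ is then a product $\Gamma_1\times\cdots\times\Gamma_l$ of simple Chevalley groups, with trivial centralizer. The restriction of $S$ to it has a summand $S_1\boxtimes\cdots\boxtimes S_l$. Each $S_i$ is simple and lies in the principal block, so it is not projective and has a witness $(E_i,x_i)$. Put $E=\prod E_i$. The point $x=(c_1x_1,\dots,c_lx_l)$ lies in $V_E(S)$, and spans $E$ for generic scalars $c_i$. The group $C_G(E)$ normalizes each $\Gamma_i$, so it embeds in $\prod C_{\aut(\Gamma_i)}(E_i)$ and is a $p$-group. Theorem~\ref{transfer} applies again.
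\end{proof}

\section{Appendix: commuting operators and rank two}
Lemma~\ref{operators}(b) is a special case of known results on restriction to hypersurfaces~\cite{AI}. Here is a direct argument.

\begin{proof}[Proof of Lemma~\ref{operators}(b)]
By symmetry it is enough to prove one implication. Suppose $u$ acts freely, and write the space as $Y/u^pY$ with $Y$ free of finite rank over $k[[u]]$. Lift $f$ to an endomorphism of $Y$. Then $f^{p-1}=u^pz$ for an endomorphism $z$ commuting with $f$, and
\[ (u+f)^p=u^p(1+fz). \]
As $f$ is nilpotent modulo $u$, the factor $1+fz$ is invertible. Hence $v=u+f$ is injective on $Y$, and our space is $Y/v^pY$. On it the kernel of $v$ equals the image of $v^{p-1}$, so $v$ acts freely.
\end{proof}

\begin{lemma}\label{G2}
In type $G_2$ with $p\neq3$ and $q\geq4$, assume~\eqref{standing}. Then the operator~\eqref{xi} does not act freely on $L(\lambda)$.
\end{lemma}

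\begin{proof}
Each $\sigma^{-n_0}b_i$ is conjugate into a short root subgroup. The highest coroot is $2\alpha_1^\vee+3\alpha_2^\vee$. Its value on $\lambda$ is at most $5(p-1)$, and at most $5(p-1)-2$ if $n_0=0$. This is less than $(p-1)p^{n_i}$ for all $i\geq1$, including when $q=4$. As in Lemma~\ref{rules}(a), we may discard all terms but the first, which is conjugate to $e_{\alpha_1}^{(p^{n_0})}$. If $n_0\geq1$ or $\langle\lambda,\alpha_1^\vee\rangle<p-1$, deletion with $J=\{\alpha_1\}$ finishes the proof.

It remains to show that $e_{\alpha_1}$ does not act freely when $\lambda=(p-1)\omega_1+a\omega_2$ with $a<p-1$. For $p\geq11$, Lusztig's character formula holds for the restricted weights of $G_2$~\cite[II.8.22]{Jantzen}. Under this hypothesis Drupieski, Nakano and Parshall~\cite{DNP} compute the support variety of $L(\lambda)$ over the Lie algebra. It is $\bar G\cdot\mathfrak u_J$, where $\mathfrak u_J$ is the nilradical of the parabolic subalgebra of $J$, and the roots of $J$ are conjugate to
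\[ \{\gamma\in\Phi:\langle\lambda+\rho,\gamma^\vee\rangle\in p\bbZ\}. \]
Here $J=\{\alpha_1\}$, so the variety contains the short root vectors, and these do not act freely.

Let $p\in\{2,5,7\}$. If $e_{\alpha_1}$ acted freely, the character of $L(\lambda)$ would be divisible by $1+e^\gamma+\cdots+e^{(p-1)\gamma}$ for each of the three positive short roots $\gamma$. These factors are coprime, so $p^3$ would divide $\dim L(\lambda)$. The known dimensions of these modules~\cite{Luebeck} show that it does not.
\end{proof}

\begin{lemma}\label{small}
For $p=2$, every nonprojective simple module $S$ for $C_2(2)'$ or $G_2(2)'$ has a witness.
\end{lemma}

\begin{proof}
The first group is alternating of degree $6$, and each of its involutions has centralizer of order $32$ in the automorphism group. Since $S$ is not projective, some $V_E(S)$ contains a nonzero point. Shrink $E$ until that point spans it.

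The second group has automorphism group $G_2(2)$. Let $E$ be the four-group generated by the root subgroups of degree $3$, for $t=1$. Its centralizer lies in a maximal parabolic subgroup whose Levi factor acts faithfully on $E$, so it is a $2$-group. Moreover $E$ lies in the subgroup $SL_3(\F_2)$ generated by the long root subgroups. The nonprojective simple modules have dimensions $1$, $6$, $14$, and restrict to that subgroup as $1$, $3\oplus3^*$, $8\oplus3\oplus3^*$. Each has a summand of odd dimension, so $V_E(S)=V_E$.
\end{proof}

\end{document}
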